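\documentclass[10pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\cO}{\mathcal O}
\newcommand{\cF}{\mathcal F}
\newcommand{\cR}{\mathcal R}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fb}{\mathfrak b}
\newcommand{\fc}{\mathfrak c}
\newcommand{\bA}{\mathbf A}
\newcommand{\Gm}{\mathbf G_m}

\begin{document}
\title{Strong factorization for algebraic stacks}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a proper birational map of smooth algebraic stacks in characteristic zero is a sequence of weighted blow-ups followed by a sequence of weighted blow-downs. The stabilizers may have positive dimension, and the centers avoid any given open substack over which the map is an isomorphism. We deduce weighted strong factorization, in every dimension, equivariantly for any linear algebraic group.
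\end{abstract}
\maketitle

\section{Introduction}

Harper's theorem \cite[Theorem 1.1]{Ha} joins two smooth Deligne--Mumford compactifications of a stack $U$ by a chain of smooth blow-ups, root constructions and their inverses, none of which touches $U$. Like the weak factorization theorem \cite{AKMW,AT} on which it rests, it does not control how often the chain changes direction. For toric varieties, Adiprasito and Pak \cite{AP} showed that one change of direction suffices if weights are allowed. Our main theorem achieves one change of direction while leaving $U$ intact, and it removes the Deligne--Mumford hypothesis.

\begin{theorem}\label{main1}
Let $X_1$ and $X_2$ be smooth algebraic stacks with a common dense open substack $U$ whose complements are simple normal crossings divisors. Suppose that $X_1\dashrightarrow X_2$ is proper, that is, some stack $X_3\supset U$ has proper birational morphisms to $X_1$ and $X_2$ that are the identity over $U$. Then there is a diagram
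$$X_1=Y_0\leftarrow Y_1\leftarrow\cdots\leftarrow Y_a=Y'_b\to\cdots\to Y'_1\to Y'_0=X_2$$
such that
\begin{enumerate}
\item every stack is smooth and contains $U$ with simple normal crossings complement, and every arrow is the identity over $U$;
\item every arrow is a weighted blow-up of a smooth center that lies in the boundary and has normal crossings with it.
\end{enumerate}
\end{theorem}

When $X_1$ and $X_2$ are proper Deligne--Mumford stacks, one may take for $X_3$ the normalization of $X_1\times X_2$ in $U$. Allowing infinite stabilizers has the following consequence for varieties.

\begin{theorem}\label{main2}
Let $G$ be a linear algebraic group, and let $X_1\dashrightarrow X_2$ be an equivariant birational map of smooth complete $G$-varieties that is an isomorphism on an invariant dense open set $U$. Then there is a smooth proper Deligne--Mumford stack with $G$-action that is obtained from each $X_i$ by weighted blow-ups of smooth $G$-invariant centers disjoint from $U$.
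\end{theorem}

Weak factorization for stacks is treated in \cite{AT,Ha,Be,BR,KT}. Strong factorization for projective threefolds, by ordinary blow-ups, was recently proved by Tschinkel and Zhang \cite{TZ}, using Cutkosky's toroidalization \cite{Cu}. Our result has two limitations. Weighted blow-ups include Harper's two operations but are more general, and we do not prove that those two suffice in Theorem \ref{main1}. Also, the common model of two varieties is an orbifold, so the classical strong factorization conjecture \cite[Conjecture 0.2.1]{AKMW} is not settled here.

As proposed in \cite[Section 6]{AKMW}, we first make the map toroidal and then appeal to the toric case. The obstacle is that an algebraic stack may have no nonconstant rational functions, so auxiliary fibrations are unavailable and the centers must be canonical. We attach to each model of $X_2$ the elementary divisors of $\Omega_{X_2}$ inside its logarithmic cotangent bundle, and we construct a principalization algorithm that keeps them monomial. We then use it to let the two sides dominate each other in turn. Each turn makes one more elementary divisor agree.

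The algorithm builds on weighted resolution \cite{ATW3,McQ,Wl}, its logarithmic versions \cite{ATW1,Qu}, and the centers aligned with a foliation of \cite{ABTW}. Our adapted coordinates are a form of the Hsiang--Pati coordinates studied in \cite{BBGM}, and the use of the graph in Step II follows \cite{ATW2,ABTW}. The new points are the truncation that makes the center canonical (Proposition \ref{center}) and the control of elementary divisors (Proposition \ref{key}).

\subsection{Assumptions}
Stacks are of finite type over a field $k$ of characteristic $0$ and have affine diagonal. Local computations are made at closed points over $\bar k$. A \emph{pair} $(Z,D)$ is a smooth stack with a simple normal crossings divisor, written as a finite union $\bigcup_{j\in S}D_j$ of smooth, possibly empty or disconnected, divisors.

\section{Background}

\subsection{Weighted blow-ups}
An \emph{admissible center} on a pair $Z$ is a filtration $(I_d)$ of $\cO_Z$ by ideals with the following form smooth-locally near its support. There are coordinates in which $D$ is a union of coordinate hyperplanes, and $I_d$ is generated by the monomials of weight $\ge d$ in some of them, $x_1,\dots,x_c$, which have positive integer weights $b_i$. At least one $x_i$ defines a branch of $D$.

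The \emph{weighted blow-up} is formed as follows \cite{ATW3,Wl}. Take the spectrum of the extended Rees algebra $\cO_Z[s,x'_1,\dots,x'_c]$, where $x_i=s^{b_i}x'_i$, remove the locus $x'=0$, and take the stack quotient by $\Gm$. The result is a pair, with new boundary divisor $s=0$. Ordinary blow-ups are the case $b_i=1$, and root constructions are the case $c=1$.

A composite of such blow-ups is an \emph{admissible sequence}. It is \emph{toroidal} if it consists of roots along boundary components and ordinary blow-ups of boundary strata. Every ideal generated by monomials in the $D_j$ is made invertible by a toroidal sequence that depends only on the exponents.

A \emph{modification} of $Z$ is a proper birational morphism $Y\to Z$ that is an isomorphism over $Z-D$. If $Y$ is a pair, its boundary is understood to be the preimage of $D$. A modification has finite diagonal. So if $Q$ is a normal modification of $Z$, a $Z$-morphism $Q\to Y$ is unique up to unique isomorphism, and its existence is a smooth-local question on $Q$.

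\subsection{The boundary torsor}\label{torsor}
Let $A$ be a Deligne--Mumford pair of pure dimension $n$, and let $\tilde A\to A$ be the $\Gm^S$-torsor of trivializations of the bundles $\cO(D_j)$. The canonical sections give a smooth equivariant morphism $u=(u_j)\colon\tilde A\to\bA^S$, and $\Omega_{\tilde A/\bA^S}$ is the pullback of $\Omega_A^{\log}=\Omega_A(\log D)$.

A \emph{chart} is a scheme $T$, \'etale over $\tilde A$, with functions $y_1,\dots,y_n$ such that $(u,y)$ is \'etale. We write $\partial_i=\partial/\partial y_i$. \emph{Monomial} means monomial in $u$, and differentials are relative to $\bA^S$, so monomials behave as constants.

A modification of pairs lifts locally to the torsors, over a monomial map of the bases. If a center is generated by some of the coordinates $u_j,y_i$, then the substitution $x=s^bx'$ produces a chart of the blow-up, with $s$ as the new boundary variable.

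\subsection{Dominating a modification}
The following is a form of Chow's lemma; compare \cite{Ry}.

\begin{lemma}\label{chow}
Let $Y\to Z$ be a modification of a pair. There is an ideal $\fc\subset\cO_Z$, trivial off the boundary, with the following property: if $Q\to Z$ is a modification of pairs and $\fc\cO_Q$ is invertible, then $Q$ maps to $Y$ after roots along its boundary. If $Y\to Z$ is an admissible sequence, then $\fc$ may be chosen so that $\fc\cO_Y$ is invertible.
\end{lemma}

\begin{proof}
Let $\bar Y\to Z$ be the relative coarse space \cite[Theorem 3.1]{AOV}. By \cite[Th\'eor\`eme 6.5]{LMB} there is a smooth surjection $V\to Z$ from an affine scheme, with geometrically connected fibers. By \cite[I.5.7.12]{RG}, $\bar Y\times_ZV$ is dominated by the blow-up of an ideal $\fb\subset\cO_V$ that is trivial off the boundary.

A smooth algebra with geometrically integral fibers is a projective module \cite[I.3.3.1]{RG}. Hence there is a smallest ideal $\fc$ with $\fb\subset\fc\cO_V$, and its formation commutes with base change. If $\fc\cO_Q$ is invertible, then $\fb$ and $\fc$ generate the same ideal on an open part of $V\times_ZQ$ that meets every fiber over $Q$. This smooth cover of $Q$ maps to $\bar Y$, so $Q$ does too.

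Over a strict henselization $T$ of an atlas of $Q$, the stack $Y\times_{\bar Y}T$ is $[T'/H]$, with $H$ a finite group and $T'\to T$ finite. Off the boundary, $T'$ is an $H$-torsor. By Abhyankar's lemma it acquires a section after we extract $|H|$-th roots of the boundary coordinates, and the section extends by normality. This proves the first claim.

For the second, write the sequence as $Y\to Z_1\to Z$, where $Z_1\to Z$ blows up $(I_d)$. Let $\fc_1$ be an ideal on $Z_1$ given by induction, and let $N$ be a common multiple of the weights. Then $I_N\cO_{Z_1}=(s^N)$. Conversely, if $I_N\cO_Q$ is invertible, it equals $(e^N)$ after roots. The functions $x_i/e^{b_i}$ are then regular and have no common zero, so they define a map $Q\to Z_1$.

Locally on $Z$, the ideal $\fc_1$ is generated by finitely many homogeneous elements $h$ of the extended Rees algebra. For a large multiple $d$ of $N$, the elements $s^dh^N(x_i')^{(d-N\deg h)/b_i}$ have degree zero, and so lie in $\cO_Z$. Thus the contraction $\mathfrak d\subset\cO_Z$ of $s^d\fc_1^N$ generates an ideal on $Z_1$ with the same integral closure as $s^d\fc_1^N$. On a pair modifying $Z_1$, the pullback of $\mathfrak d$ is therefore invertible exactly when that of $\fc_1$ is. Take $\fc=I_N\mathfrak d$.
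\end{proof}

\section{Principalization in Adapted Coordinates}

In this section $A$ is a Deligne--Mumford pair of pure dimension $n$, $\fa\subset\cO_A$ is an ideal, and $M\subset\Omega_A^{\log}$ is a coherent subsheaf. On a modification, $M$ denotes the image of its pullback.

\subsection{Adapted coordinates}

\begin{definition}
A chart is \emph{adapted} if
$$M=\bigoplus_i m_i\cO_T\,dy_i,\qquad m_1\mid m_2\mid\cdots\mid m_n,$$
where each $m_i$ is a monomial or zero. We call $(A,M)$ \emph{adapted} if adapted charts cover $\tilde A$.
\end{definition}

Assume from now on that $(A,M)$ is adapted. The product $m_1\cdots m_j$ generates the ideal of $j\times j$ minors of $M$, so the \emph{elementary divisors} $m_i$ are intrinsic up to units. For $i<l$ put $g_{il}=m_l/m_i$, with $0/0=1$. Indices $i<l$ lie in the same \emph{block} at a point $q$ if $g_{il}$ is a unit at $q$.

Adaptedness near $q$ is preserved by constant linear changes within blocks, and by triangular changes, in which the new $y_i$ depends only on $u,y_1,\dots,y_i$. If $y^\sharp$ is a second adapted system, then $m_i\,dy_i^\sharp\in M$ gives
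\begin{equation}\label{jac}
\partial_ly_i^\sharp\in(g_{il})\qquad(i<l).
\end{equation}
In particular, the Jacobian matrix at $q$ is block triangular.

\subsection{Presentations}

\begin{definition}
A \emph{presentation} of $\fa$ on a chart consists of rational weights $w_1,\dots,w_n\in[0,1]$ and finite sets $\cF_n,\dots,\cF_0$. The members of $\cF_j$ are pairs $(f,d)$, where $d>0$ is rational and $\partial_lf=0$ for $l>j$. The set $\cF_n$ consists of generators of $\fa$ with $d=1$, and for each $j\ge1$ we require the following.
\begin{enumerate}
\item[(a)] If $w_j>0$, each $(f,d)\in\cF_j$ satisfies
$$f\equiv\sum_{kw_j<d}f_ky_j^k\pmod{y_j^{\lceil d/w_j\rceil}},$$
and $\cF_{j-1}$ consists of the pairs $(f_k,d-kw_j)$. Moreover, for some $(f,d)\in\cF_j$ the number $o=d/w_j$ is an integer and $\partial_j^{o-1}f$ is $y_j$ times a unit.
\item[(b)] If $w_j=0$, then for each $(f,d)\in\cF_j$ the derivatives $\partial_j^kf$, $k\ge0$, generate the same ideal as finitely many functions $f_k$, and $\cF_{j-1}$ consists of the pairs $(f_k,d)$.
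\end{enumerate}
The \emph{invariant} of a weight vector $w$ is $(1/w_n,\dots,1/w_1)$. Invariants are ordered lexicographically, with $1/0=\infty$. The presentation \emph{vanishes at $q$} if the $y_j$ with $w_j>0$ and the functions in $\cF_0$ vanish at $q$.
\end{definition}

\begin{lemma}\label{exist}
Let $q$ be a point of a chart at which $\fa$ vanishes. After a triangular change of coordinates, $\fa$ has a presentation vanishing at $q$ on an \'etale neighborhood of $q$. The possible invariants form a well-ordered set.
\end{lemma}

\begin{proof}
Work in the henselization, with coordinates centered at $q$. Suppose that $\cF_j$ has been constructed and that its functions vanish at $q$. Let $1/w_j$ be the least value of $o/d$, where $(f,d)\in\cF_j$ and $o$ is the order of $f$ on the $y_j$-axis.

If this value is finite, choose $f$ attaining it. By Hensel's lemma, $\partial_j^{o-1}f$ is a unit times $y_j-h(u,y_1,\dots,y_{j-1})$. Take this difference as the new $y_j$; the operators $\partial_l$ with $l\ge j$ do not change. Let the $f_k$ be the Taylor coefficients in $y_j$. If the value is infinite, take finitely many Taylor coefficients of each $f$ that generate the ideal of all of them. In both cases the new functions vanish at $q$.

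All degrees $d$ lie in $(0,1]$, so $w_j\le1$. Given $w_n,\dots,w_{j+1}$, only finitely many degrees can occur in $\cF_j$. Hence $1/w_j$ lies in a well-ordered set.
\end{proof}

Let $R$ be the completed local ring of a chart at $q$, let $R_0$ be that of $\bA^S$ at $u(q)$, and put $R_j=R_0[[y_1-y_1(q),\dots,y_j-y_j(q)]]$. Take coordinates $y'$ of $R$ over $R_0$ vanishing at $q$, rational weights $w'_j\ge0$, and a decreasing multiplicative family of ideals $\fb_d\subset R_0$, $d\in\mathbf Q$, which are proper exactly for $d>0$. These data define a filtration
$$F(y',w',\fb)_d=\Big\{\sum_\beta c_\beta y'^\beta:\ c_\beta\in\fb_{d-\beta\cdot w'}\Big\}.$$
We call it \emph{triangular for $y$} if $R_j=R_{j-1}[[y'_j]]$ for all $j$. We say that it \emph{contains $\fa$} if $\fa\subset F_1$, and that it \emph{contains $\cF_j$} if $f\in F_d$ for all $(f,d)\in\cF_j$.

We will use the following \emph{replacement rule}: if $y''$ are coordinates vanishing at $q$ with $y''_j\in F_{w'_j}$ for all $j$, then $F=F(y'',w',\fb)$. Indeed, an automorphism of a noetherian ring that maps an ideal into itself maps it onto itself.

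\begin{lemma}\label{compare}
Fix a presentation with invariant $\alpha$, and any point $q$ of its chart. A triangular filtration $F$ at $q$ that contains $\fa$ has invariant at most $\alpha$. If equality holds, then $y_j\in F_{w_j}$ for all $j$ and $F$ contains $\cF_0$. Conversely, a filtration with these two properties contains $\fa$ and every $\cF_j$.
\end{lemma}

\begin{proof}
Suppose that $F$ contains $\cF_j$ and that $w'_j\le w_j$. It suffices to show that $w'_j=w_j$, that $y_j\in F_{w_j}$, and that $F$ contains $\cF_{j-1}$. On $R_j$ the operator $\partial_j$ is a unit times $\partial/\partial y'_j$, so it lowers $F$ by at most $w'_j$. This settles the case $w_j=0$.

If $w_j>0$, then (a) gives $y_j\in F_{d-(o-1)w'_j}\subset F_{w_j}$. The coefficient of $y'_j$ in $y_j$ is a unit, so $w'_j=w_j$. Taylor's formula
$$k!\,f_k=\sum_{i\ge0}(-y_j)^i\,\partial_j^{k+i}f/i!$$
now gives $f_k\in F_{d-kw_j}$. The converse follows from (a) and (b) by increasing induction on $j$.
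\end{proof}

Let $a(q,y)$ be the largest invariant of a filtration that is triangular for $y$ and contains $\fa$. By the two lemmas, it is the invariant of the presentation built in Lemma \ref{exist}. It depends only on the restrictions of $\fa$ and $y$ to the fiber of $u$, since every proper $\fb_d$ may be enlarged to the maximal ideal. Put
$$a(q)=\min\{a(q,y):\ y\text{ adapted near }q\},$$
and put $a(q)=0$, smaller than every invariant, if $\fa$ is trivial at $q$. The function $a$ is $\Gm^S$-invariant, so it is a function on $A$.

\subsection{The canonical center}
Consider a presentation on an adapted chart. For $(f,d)\in\cF_0$, let $\mathfrak m(f)$ be the ideal generated by $f$ and its iterated derivatives under the operators $u_j\partial/\partial u_j$. Since $f$ depends only on $u$, this is locally the smallest monomial ideal containing $f$. Its formation commutes with dominant monomial substitutions.

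Let $\Pi$ be the convex hull of the sets $\gamma/d+\mathbf R^S_{\ge0}$, for the pairs $(u^\gamma,d)$ of the following two kinds:
\begin{enumerate}
\item[(i)] $u^\gamma$ is a monomial generator of $\mathfrak m(f)$, where $(f,d)\in\cF_0$;
\item[(ii)] $u^\gamma=g_{il}\ne0$ and $d=w_i-w_l>0$, where $i<l$.
\end{enumerate}
For $d>0$ let $\fb_d$ be generated by the $u^\gamma$ with $\gamma\in d\,\Pi$. Let $J$ be the filtration generated by the $\fb_d$ and by the $y_j$ in degree $w_j$. Its support $|J|$ is the common zero locus of the $y_j$ with $w_j>0$ and of the monomials in (i) and (ii). We have $\fa\subset J_1$.

The monomials of kind (ii) are the truncation mentioned in the introduction. They keep the $m_i$ in order after blowing up, and they make $J$ compatible with other adapted coordinates.

\begin{lemma}\label{align}
Let $y$ and $y^\sharp$ be adapted coordinates centered at $q$, and suppose that the leading principal minors of $\partial y^\sharp/\partial y$ are nonzero at $q$. Let $F=F(y,w,\fb)$, where $g_{il}\in\fb_{w_i-w_l}$ for all $i<l$. Then $F$ is triangular for $y^\sharp$, with the same weights.
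\end{lemma}

\begin{proof}
Fix $i$. The ideal $\mathfrak i=\sum_{l>i}(g_{il}y_l)$ lies in $F_{w_i}$. Let $\pi\colon R\to R_i$ set $y_{i+1},\dots,y_n$ to zero. By the hypothesis on minors, $\pi$ maps $R_i^\sharp=R_0[[y_1^\sharp,\dots,y_i^\sharp]]$ isomorphically onto $R_i$. Let $y''_i\in R_i^\sharp$ be the preimage of $y_i$.

By \eqref{jac}, we have $y_j^\sharp\equiv\pi(y_j^\sharp)$ modulo $\mathfrak i$ for $j\le i$. Hence $y_i''\equiv y_i$ modulo $\mathfrak i$, and so $y_i''\in F_{w_i}$. The value of $\partial y_i''/\partial y_i^\sharp$ at $q$ is a ratio of consecutive leading minors, so $y''$ is triangular for $y^\sharp$. The replacement rule finishes the proof.
\end{proof}

\begin{proposition}\label{center}
For a presentation with invariant $\alpha$ on an adapted chart, $a(q)\le\alpha$ at every point, with equality exactly on $|J|$. At a point of $|J|$, the filtration $J$ depends only on $M$ and $\fa$.
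\end{proposition}

\begin{proof}
The inequality is Lemma \ref{compare}. Suppose that $a(q)=\alpha$. By the same lemma, the presentation vanishes at $q$. It also vanishes at the nearby points of the $\Gm^S$-orbit of $q$, since $a$ is invariant. So the functions in $\cF_0$ lie in the ideal generated by the $u_j$ that vanish at $q$, and the monomials (i) vanish at $q$.

Suppose that a monomial (ii) is a unit at $q$. Then $w_j>w_{j+1}$ for some $j,j+1$ in one block. Center the coordinates at $q$. By (a), some $(f',d')\in\cF_j$ has order at most $d'/w_j$ on the $y_j$-axis. It comes from a pair $(f,d)\in\cF_{j+1}$, and $f$ has order less than $d/w_{j+1}$ on the $(y_j,y_{j+1})$-plane. Indeed, this order is finite if $w_{j+1}=0$, and it is at most $k+(d-kw_{j+1})/w_j$ if $w_{j+1}>0$ and $f'=f_k$.

Now replace $y_j$ by $y_j+cy_{j+1}$, with $c$ general. The coordinates remain adapted, and the $y_{j+1}$-axis becomes a general line in that plane. Continuing the construction of Lemma \ref{exist} from $\cF_{j+1}$ gives an invariant smaller than $\alpha$, a contradiction. Thus $q\in|J|$.

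Conversely, let $q\in|J|$. Take adapted coordinates centered at $q$ that attain $a(q)$, and let $y^\sharp$ be obtained from them by a general linear change within the blocks. Lemmas \ref{exist} and \ref{compare} hold unchanged with the entries of this linear change as further parameters beside $u$. They show that $a(q,y^\sharp)\le a(q)$, hence that equality holds. The Jacobian $\partial y^\sharp/\partial y$ at $q$ is block triangular with general diagonal blocks, so Lemma \ref{align} applies. Thus $J$ is triangular for $y^\sharp$, and $a(q)=a(q,y^\sharp)\ge\alpha$.

For uniqueness, change $y^\sharp$ triangularly so that it carries a presentation vanishing at $q$, with filtration $J^\sharp$. Its weights are again $w$, and $q\in|J^\sharp|$ by the first part. By Lemma \ref{compare}, $y_j^\sharp\in J_{w_j}$ and $J$ contains $\cF_0^\sharp$. The ideals $\fb_d$ are monomial, and the pairs (ii) are the same for both presentations. Hence $J^\sharp\subset J$ at $q$.

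It follows that the $(i,l)$ entry of $\partial y^\sharp/\partial y$ vanishes at $q$ unless $w_l\ge w_i$. The inverse of the block diagonal part of this matrix has the same property. Applying it to $y^\sharp$ gives adapted coordinates that still define $J^\sharp$, and whose Jacobian at $q$ has identity diagonal blocks. By Lemma \ref{align} with the roles exchanged, $J^\sharp$ is triangular for $y$. As before, this gives $J\subset J^\sharp$. A single general $y^\sharp$ serves for any two given presentations, so they define the same filtration.
\end{proof}

Let $\alpha\ne0$ be the maximum of $a$. By the proposition, the filtrations $J$ at the points where $a=\alpha$ glue to a filtration on $\tilde A$ that is trivial elsewhere. It is invariant under $\Gm^S$ and under the Galois group of $k$, so it descends to $A$. We call it the \emph{canonical center}.

\begin{remark}\label{product}
Suppose that a chart of another adapted pair has the form $T\times\bA^c\times\bA^{c'}$, with extra coordinates $x,x'$, module $M\oplus\langle dx\rangle$ and ideal $\fa+(x')$. Put $x$ first, with weight $0$, and $x'$ last, with weight $1$. A presentation on $T$ then extends to the product with the same $\Pi$. By Proposition \ref{center}, the invariant at a zero of the ideal is $(1,\dots,1,a,\infty,\dots,\infty)$, and the canonical center is generated by $J$ and by $x'$ in degree $1$.
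\end{remark}

\subsection{The algorithm}

\begin{proposition}\label{algorithm}
Suppose that $a\le\beta$ off the boundary. There is an admissible sequence, along which $(A,M)$ stays adapted, after which the transform of $\fa$ satisfies $a\le\beta$ everywhere. Each step is of one of two types.
\begin{enumerate}
\item A toroidal step. The transform of $\fa$ is its pullback.
\item A \emph{main step}. In a presentation of the canonical center, it blows up the $y_i$ with $w_i>0$, with weights $Nw_i$, and one $u_j$, with weight $1$. The transform of $\fa$ is $s^{-N}\fa$, and the new elementary divisors are $s^{Nw_i}m_i$, in the same order.
\end{enumerate}
In particular, taking $\beta=0$, an ideal that is trivial off the boundary is made invertible.
\end{proposition}

\begin{proof}
By well-ordering, it suffices to lower the maximum $\alpha$ of $a$ when $\alpha>\beta$. Cover $|J|$ by finitely many presentations, and let $N$ be a common denominator of their weights. The polyhedra $\Pi$ are nonempty, since $|J|$ lies in the boundary.

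Under a toroidal sequence, presentations pull back to presentations, and the pairs (i) and (ii) pull back as well. By blowing up strata we may therefore arrange that, near each point and up to units, $\Pi$ has a single vertex. By taking roots we may arrange that this vertex is $N\gamma$ with $\gamma$ integral. Put $\mu=u^\gamma$. Locally, $|J|$ is then the divisor $\mu=0$ in the smooth locus $H=\{y_i=0:w_i>0\}$. Each of its irreducible components has a multiplicity in $\mu$, which is determined by $J$.

Choose $j$ such that $D_j$ contains a component of $|J|$, and let $C$ be the union of all such components. Near $C$ we have $u_j\mid\mu$. The filtration generated near $C$ by $J$ and by $u_j$ in degree $1/N$ is, after multiplying degrees by $N$, an admissible center of the form described in (2). Blow it up.

A pair $(f,d)$ of the presentation has $f\in J_d$, so $s^{Nd}$ divides $f$. The pairs $(f/s^{Nd},d)$ satisfy (a) and (b) in the coordinates $y_i'=y_i/s^{Nw_i}$, and so form a presentation of $s^{-N}\fa$ with the same weights. Also
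$$M=\bigoplus s^{Nw_i}m_i\cO\,dy_i'.$$
These monomials still divide each other in order: if $i<l$ and $w_i>w_l$, then $\mu^{N(w_i-w_l)}$ divides $g_{il}$ by (ii). So the new chart is adapted.

Each monomial in (i) and (ii) is divided by $s^{Nd}$, so $\mu$ is replaced by $\mu/s$. By Proposition \ref{center}, we still have $a\le\alpha$, with equality exactly on the divisor $\mu/s=0$ in the strict transform of $H$. This strict transform maps isomorphically to $H$. Hence the sum of the multiplicities of the components of $|J|$ has decreased. After finitely many main steps the value $\alpha$ no longer occurs.
\end{proof}

\section{Invariance of elementary divisors under principalization}

Fix a smooth scheme $V$ of pure dimension $n$, with a simple normal crossings boundary. We consider pairs $P$ that are modifications of $V$, and we take for $M$ the image of the \emph{ordinary} cotangent bundle $\Omega_V$ in $\Omega_P^{\log}$. We call $P$ \emph{adapted} if $(P,M)$ is. Its elementary divisors $m_i^P$ are then nonzero.

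An \emph{arc} is a morphism from the spectrum of $\Lambda=\bar k[[\tau]]$ to $V$ whose generic point lies off the boundary. After a ramified base change, it lifts to any finite collection of modifications. Let $v$ be the valuation of $\Lambda$ and $K$ its fraction field. Let $\cR$ be the completed local ring of $V_K$ at the $K$-point given by the arc.

Lift the arc to an adapted chart $T$ of $P$. The generic fiber of $T\times_{\bA^S}\operatorname{Spec}\Lambda$ is \'etale over $V_K$. Let $Y_i$ be $y_i$ minus its value on the arc. Then $\cR=K[[Y]]$, functions on $T$ expand in $\Lambda[[Y]]$, and monomials become elements of $\Lambda$. For $0\ne\lambda\in\Lambda$, put
$$\nu_i=\begin{cases}\lambda/m_i&\text{if }v(m_i)<v(\lambda),\\ 1&\text{otherwise,}\end{cases}
\qquad\cR_P(\lambda)=\Lambda[[Y_1/\nu_1,\dots,Y_n/\nu_n]]\subset\cR.$$

\begin{lemma}\label{disc}
Let $Q\to P$ be a morphism of adapted modifications of $V$. Then $v(m_i^P)\le v(m_i^Q)$ for all $i$. If
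$$\max\{v(\lambda),v(m_i^P)\}=\max\{v(\lambda),v(m_i^Q)\}\quad\text{for all }i,$$
then $\cR_P(\lambda)=\cR_Q(\lambda)$.
\end{lemma}

\begin{proof}
Along the arc we have $\Lambda$-lattices $M\subset\Omega_P^{\log}\subset\Omega_Q^{\log}$, which gives the inequalities.

A local lift of $Q\to P$ to the torsors, followed by a $\Lambda$-point of the torus, matches the two lifted arcs. So $Y_i^P\in\Lambda[[Y^Q]]\subset\cR_Q(\lambda)$. If $\nu_i^P\ne1$, then $d(Y_i^P/\nu_i^P)$ lies in $\lambda^{-1}M$. Since $\lambda$ divides every $m_l^Q\nu_l^Q$, this form is an $\cR_Q(\lambda)$-linear combination of the $d(Y_l^Q/\nu_l^Q)$. As $Y_i^P$ has no constant term and $\mathbf Q\subset\Lambda$, we get $Y_i^P/\nu_i^P\in\cR_Q(\lambda)$.

Thus $\cR_P(\lambda)\subset\cR_Q(\lambda)$. For either pair, $\bigwedge_id(Y_i/\nu_i)$ generates $(\prod_im_i\nu_i)^{-1}\det M$. By hypothesis the two products have the same valuation. The Jacobian of the inclusion is therefore a unit, and the rings are equal.
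\end{proof}

\begin{proposition}\label{key}
Let $Z\to P$ be a morphism of adapted modifications of $V$, and let $1\le r\le n$. Suppose that $v(m_i^Z)=v(m_i^P)$ for all $i>r$ and all arcs. Let $\fa\subset\cO_P$ be trivial off the boundary, with $\fa\cO_Z$ invertible. Then every pair $P'$ in the sequence of Proposition \ref{algorithm} for $\fa$ satisfies, on every arc,
\begin{equation}\label{bound}
v(m_i^{P'})=v(m_i^Z)\quad(i>r),\qquad v(m_r^{P'})\le v(m_r^Z).
\end{equation}
\end{proposition}

\begin{proof}
Fix an arc. By Lemma \ref{disc}, \eqref{bound} holds for $P$. The numbers $v(m_i)$ are unchanged by a toroidal step, and by a main step whose center misses the arc. So assume \eqref{bound} for $P'$, and consider a main step on $P'$ with $v(s)>0$. Let $\fa'$ be the transform of $\fa$ on $P'$.

Put $\lambda=m_r^Z\in\Lambda$. For each of $Z$, $P$ and $P'$, the number $\max\{v(\lambda),v(m_i)\}$ equals $v(\lambda)$ when $i\le r$, and $v(m_i^Z)$ when $i>r$. Hence
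$$\cR_{P'}(\lambda)=\cR_P(\lambda)=\cR_Z(\lambda).$$
On $Z$ the ideal $\fa$ is generated by a monomial, so in this ring it is generated by an element of $\Lambda$. The same then holds for $\fa'$, say $\fa'\cR_{P'}(\lambda)=(c)$. Evaluating on the arc gives $v(c)=v(\fa')\ge Nv(s)$.

Let $l$ be the largest index with $w_l>0$. If there is none, or if $l<r$, the step does not change $m_r,\dots,m_n$. So suppose that $l\ge r$. By (b), the functions in $\cF_l$ have degree $1$ and lie in the ideal generated by the derivatives of $\fa'$ with respect to $y_{l+1},\dots,y_n$. By (a), one of them has a derivative of order $1/w_l$ in $y_l$ that is a unit at the closed point of the arc. Hence some $h\in\fa'$ has a unit coefficient at a term
$$Y_l^{\,o}\prod_{i>l}Y_i^{\beta_i},\qquad o\le1/w_l.$$
We have $\nu_i=1$ for $i>r$. In the variables $Y_i/\nu_i$, this coefficient therefore has valuation $o\,v(\nu_l)$, and it is divisible by $c$. So
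$$v(\nu_l)\ge Nw_l\,v(s)>0.$$
This forces $l=r$, and then it says that $v(s^{Nw_r}m_r^{P'})\le v(\lambda)$. Thus \eqref{bound} holds after the step.
\end{proof}

\section{The Construction}

We may assume that $U$ is irreducible. Put $X=X_2$, and fix a smooth surjection $V\to X$ from an affine scheme of pure dimension $n$. A pair $Z$ modifying $X$ is \emph{adapted} if the Deligne--Mumford pair $Z\times_XV$ is adapted in the sense of Section 4.

Proposition \ref{algorithm} applies to an ideal on such a $Z$. Indeed, the two projections $V\times_XV\to V$ are \'etale-locally products with an affine space. By Remark \ref{product} with $c'=0$, the two pullbacks of the canonical center agree, so the main steps descend to $Z$. The toroidal steps are specified by the boundary divisors, so they descend as well.

\subsection{\sc Step I -- Reduction to a morphism}
Apply Lemma \ref{chow} to $X_3\to X_1$. Functorial principalization \cite[Chapter 3]{Ko} makes the resulting ideal invertible by ordinary blow-ups of admissible centers. After taking roots, we have an admissible sequence $Y\to X_1$ with a morphism $Y\to X_3$. In particular, $Y$ is a modification of $X$.

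\subsection{\sc Step II -- Adapting the first model}

\begin{lemma}
There is an admissible sequence $Z_0\to Y$ with $Z_0$ adapted.
\end{lemma}

\begin{proof}
Let $\Gamma\to Y\times_XV$ be an \'etale surjection from an affine scheme. Let $A=\Gamma\times V$, with boundary pulled back from $\Gamma$, and let $M$ be the pullback of $\Omega_V$ from the second factor. Then $(A,M)$ is adapted: its first $n$ elementary divisors are $1$ and its last $n$ are $0$.

Embed $\Gamma$ in $A$ as the graph of $\Gamma\to V$, with ideal $\fa$. Off the boundary $\Gamma\to V$ is \'etale, so there $a\le\beta=(1,\dots,1,\infty,\dots,\infty)$, with $n$ entries of each kind. Apply Proposition \ref{algorithm} with this $\beta$.

We claim that the transform of $\fa$ always defines a substack $\Gamma'$ whose torsor is smooth of relative dimension $n$ over $\bA^S$, and that $\Gamma'\to\Gamma$ is an admissible sequence. This is clear for a toroidal step. At a point of the center of a main step, take generators $\phi_1,\dots,\phi_n$ of the ideal with independent differentials. They lie in $J_1$, and all weights are at most $1$. So on the fiber of $u$, their linear terms involve only coordinates of weight $1$. By the replacement rule, $n$ of these coordinates may be replaced by the $\phi_i$ without changing the center. The center thus restricts to an admissible center on $\Gamma'$, and the transform $(\phi_i/s^N)$ defines its weighted blow-up. This proves the claim.

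At the end we have $a\le\beta$. At each point of $\Gamma'$ there is then a presentation on an adapted chart with $w_{n+1}=\dots=w_{2n}=1$. Condition (a) shows successively that $y_{2n},\dots,y_{n+1}$ lie in the ideal of $\Gamma'$. So they generate it, and $y_1,\dots,y_n$ are coordinates on $\Gamma'$. Restricting $M=\bigoplus_{i\le n}m_i\cO\,dy_i$ shows that the image of $\Omega_V$ on $\Gamma'$ is adapted.

It remains to descend the sequence to $Y$. Perform the same construction, with the same toroidal steps, for $\Gamma\times_Y\Gamma\to V\times_XV$. Under either projection, this map is \'etale-locally the product of $\Gamma\to V$ with some $\bA^c$. We are therefore in the situation of Remark \ref{product} with $c'=c$, where $x'$ is the difference of the two sets of extra coordinates. Along the graph, this situation persists after a main step, with $x'/s^N$ in place of $x'$. At each step, both pullbacks of the center on $\Gamma'$ thus equal the center computed upstairs, so it descends.
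\end{proof}

\subsection{\sc Step III -- Adapting the second model}
On the torsor of $V$, a local equation of $D_j$ has the form $x_j=u_jt_j$ with $t_j$ a unit, and $dx_j=u_j\,dt_j$. The $t_j$ and the remaining coordinates of $V$ form a chart in which $\Omega_V$ is diagonal, with entries $u_j$ and $1$. So $X$ becomes adapted after a toroidal sequence that makes all the ideals $(u_i,u_j)$ invertible.

Now apply Proposition \ref{algorithm} to the pullback of the ideal that Lemma \ref{chow} attaches to $Z_0\to X$, and take roots. We obtain an admissible sequence $Z_1\to X$, with $Z_1$ adapted, and a morphism $Z_1\to Z_0$.

\subsection{\sc Step IV -- Reduction to a logarithmically \'etale morphism}
Put $Z_{-1}=X$. We construct adapted modifications
$$Z_{n+1}\to Z_n\to\cdots\to Z_1\to Z_0$$
of $X$ with the following properties for $1\le p\le n+1$.
\begin{enumerate}
\item The composite $Z_p\to Z_{p-2}$ is an admissible sequence.
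\item On every arc, $v(m_i^{Z_p})=v(m_i^{Z_{p-1}})$ for $i>n+1-p$.
\end{enumerate}
Step III is the case $p=1$. Given $Z_p$ with $p\le n$, put $r=n+1-p$. Let $\fc$ be the ideal that the second part of Lemma \ref{chow} attaches to $Z_p\to Z_{p-2}$. Then $\fa=\fc\cO_{Z_{p-1}}$ becomes invertible on $Z_p$. Principalize $\fa$ by Proposition \ref{algorithm} and take roots. This gives an admissible sequence $Z_{p+1}\to Z_{p-1}$, with $Z_{p+1}$ adapted, which factors through $Z_p$.

Proposition \ref{key} gives $v(m_i^{Z_{p+1}})\le v(m_i^{Z_p})$ for $i\ge r$. Lemma \ref{disc}, applied to $Z_{p+1}\to Z_p$, gives the reverse inequality. This is (2) for $p+1$.

For $p=n+1$ all the elementary divisors agree. After base change to $V$, the map on logarithmic cotangent bundles induced by $Z_{n+1}\to Z_n$ therefore has unit determinant along every arc. So this morphism is logarithmically \'etale.

\subsection{\sc Step V -- Proof of the main theorems}

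\begin{proof}[Proof of Theorem \ref{main1}]
By Steps I--IV, $Z_p$ is obtained by an admissible sequence from $X_1$ when $p$ is even, and from $X_2$ when $p$ is odd. By Proposition \ref{toroidal}, $Z_n$ and $Z_{n+1}$ have a common modification that is obtained from each by a toroidal sequence.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main2}]
By functorial principalization we may assume that the complements of $U$ are simple normal crossings divisors whose smooth pieces $D_j$ are $G$-invariant. Apply Theorem \ref{main1} to the stacks $[X_i/G]$, taking for $X_3$ the quotient of the closure of the graph. Both maps from the common model factor through one map to $X_3$, so the diagram lies over $BG$. Pull it back along $\operatorname{Spec}k\to BG$.
\end{proof}

\appendix
\section{Fans and logarithmically \'etale modifications}

We use the following theorem of Adiprasito and Pak.

\begin{theorem}[{\cite[Theorem 1.1]{AP}}]\label{ap}
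Two rational simplicial fans with the same support have a common refinement obtained from each by stellar subdivisions along rational rays.
\end{theorem}

The translation of stellar subdivisions into roots and blow-ups in the next proof is the one used in destackification \cite{Be0}.

\begin{proposition}\label{toroidal}
Let $Z\to P$ be a logarithmically \'etale modification of irreducible pairs. Then there are toroidal sequences $Z'\to Z$ and $P'\to P$ with $Z'\cong P'$ over $P$.
\end{proposition}

\begin{proof}
Index the boundaries by their irreducible components. Call a pair \emph{simple} if every nonempty intersection of boundary components is irreducible. Blowing up all strata in order of increasing dimension makes a pair simple. Toroidal sequences are logarithmically \'etale, and after one on $P$ we can restore the morphism by one on $Z$. So we may assume that $P$ and $Z$ are simple.

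Let $D_1,\dots,D_t$ be the boundary components of $P$. Let $\Sigma(P)$ be the fan of coordinate cones in $\mathbf R^t$ indexed by their nonempty intersections, and define $\Sigma(Z)$ likewise. Attach to a boundary component $E$ of any pair modifying $P$ the vector $e_E=(\operatorname{ord}_ED_i)_i$. These vectors define a map $L\colon|\Sigma(Z)|\to|\Sigma(P)|$ that sends each cone linearly into a cone. A root of order $b$ along $E$ multiplies $e_E$ by $b$. Blowing up a stratum performs the stellar subdivision at the sum of its vectors. Both operations preserve simplicity.

We claim that $L$ is bijective. It suffices to show that each rational ray $\rho$ has exactly one rational ray above it. After blowing up strata, we may assume that $\rho$ corresponds to a divisor $F$ of $P$, and that any two given rays above it correspond to divisors of $Z$. Let $E$ be such a divisor. It maps into $F$ and into no other boundary component. On an atlas, let $x_1=0$ define $F$ and complete $x_1$ to coordinates. The forms $dx_1/x_1,dx_2,\dots$ pull back to a basis of $\Omega^{\log}$, so $dx_2,\dots$ are independent on $E$. Hence $E$ dominates $F$. The relative coarse space of $Z\to P$ is an isomorphism in codimension one on $P$. So exactly one divisor of $Z$ dominates $F$, and its vector lies on $\rho$. This proves the claim.

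Thus $L(\Sigma(Z))$ is a rational simplicial subdivision of $\Sigma(P)$, and Theorem \ref{ap} applies. A stellar subdivision at $\sum_Eb_Ee_E$, with positive integers $b_E$, is realized by taking the $b_E$-th root of each $E$ and then blowing up the intersection. We obtain toroidal sequences $Z'\to Z$ and $P'\to P$ with the same fan in $\mathbf R^t$. After further roots, corresponding rays carry the same vector.

We now lift $Z'\to P$ through the sequence $P'\to P$, one step at a time. The fan of each intermediate pair embeds in $\mathbf R^t$. So its boundary components pull back to the same monomials on $Z'$ as on $P'$, and the same sets of boundary components meet on both. The divisibility needed to lift through a root, and the invertibility needed to lift through a blow-up, therefore hold on $Z'$.

The resulting morphism $Z'\to P'$ is logarithmically \'etale and pulls the boundary components back to distinct reduced boundary components, so it is \'etale. A proper \'etale modification is an isomorphism.
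\end{proof}

\end{document}
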